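# The ghost effect for large temperature variations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth nondegenerate solution of the stationary ghost-effect system in a smooth bounded domain of $\mathbb R^3$ is the limit of nonnegative stationary solutions of the hard-sphere Boltzmann equation with diffuse reflection. No smallness is imposed on the temperature gradient or on the temperature ratio. The convergence is uniform, at the optimal rate $\varepsilon$ in the Knudsen number. We also justify the Knudsen layer in $L^\infty$, the first-order temperature and the second-order flow. Nondegeneracy is verified for families of data with arbitrarily large temperature variation.

## 1. Introduction

### 1.1. The problem

Let $\Omega\subset\mathbb R^3$ be bounded, connected and smooth. It need not be convex. Write $d(x)$ for the distance to $\partial\Omega$ and $\bar x$ for the nearest boundary point. Extend the outer normal $n$ smoothly to $\bar\Omega$, with $n(x)=n(\bar x)$ near $\partial\Omega$, and put $\Pi=I-n\otimes n$. Let $\gamma=\partial\Omega\times\mathbb R^3$, $\gamma_\pm=\{\pm v\cdot n>0\}$ and $d\gamma=|v\cdot n|\,dv\,dS$.

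For a smooth wall temperature $T_w>0$ we study
$$\varepsilon v\cdot\nabla F=Q(F,F),\qquad F=M_w\mathcal JF\ \text{ on }\gamma_-,\qquad \Lambda(F)=1,\tag{1.1}$$
where $Q$ is the symmetrized hard-sphere collision operator and
$$M_w=\frac{e^{-|v|^2/2T_w}}{2\pi T_w^2},\qquad \mathcal JF=\int_{v\cdot n>0}F\,v\cdot n\,dv,\qquad \Lambda(F)=\frac1{3|\Omega|}\iint|v|^2F.$$
The last condition in (1.1) fixes the mean pressure. Any other value reduces to this one by rescaling $F$ and $\varepsilon$.

Put
$$M_T=T^{-1}(2\pi T)^{-3/2}e^{-|v|^2/2T},\qquad \chi=\partial_T\log M_T=\frac{|v|^2-5T}{2T^2},\qquad B=v\otimes v-\tfrac13|v|^2I.$$
Let $\mathcal L_TG=-2Q(M_T,G)$ and $L_T\phi=M_T^{-1}\mathcal L_T(M_T\phi)$. Let $\mathcal P_T$ be the orthogonal projection onto $\ker\mathcal L_T$ in $L^2(M_T^{-1}dv)$. Inverses of $\mathcal L_T$ and $L_T$ are pseudo-inverses, and we drop the subscript when $T=T(x)$. Set $\hat A=L^{-1}(v\chi)$ and $\hat B=L^{-1}B$.

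For arbitrary smooth fields $T>0$, $j$, $\mathfrak p$, define
$$\begin{aligned}F_1&=M(j\cdot v-\hat A\cdot\nabla T),\\ F_2&=\mathfrak pM+\mathcal L^{-1}[Q(F_1,F_1)-v\cdot\nabla F_1],\\ F_3&=\mathcal L^{-1}[2Q(F_1,F_2)-v\cdot\nabla F_2].\end{aligned}\tag{1.2}$$
The *ghost system* consists of the solvability conditions $\mathcal P(v\cdot\nabla F_1)=\mathcal P(v\cdot\nabla F_2)=0$, that is,
$$\operatorname{div}j=0,\qquad \operatorname{div}(\tfrac52Tj-\kappa\nabla T)=0,\qquad \nabla\mathfrak p+\operatorname{div}\Sigma=0,\tag{1.3}$$
with $\kappa=\kappa_0T^{1/2}>0$ and $\Sigma=\int BF_2\,dv$. The boundary conditions are
$$T=T_w,\qquad j=\beta_0T_w^{-1/2}\,\Pi\nabla T,\tag{1.4}$$
where $\beta_0$ is the thermal creep coefficient (§2.3). In terms of $u=Tj$, the third equation of (1.3) has the familiar form [2, 9, 10]
$$T^{-1}u\cdot\nabla u+\nabla\tilde{\mathfrak p}=\operatorname{div}\big(2\lambda_0\sqrt T(Du)^\circ-c_1T(\nabla^2T)^\circ-c_2(\nabla T\otimes\nabla T)^\circ\big).$$
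Here $D$ is the symmetric gradient and $^\circ$ is the traceless part.

A solution that is smooth on $\bar\Omega$, with $T>0$, is **nondegenerate** if the linearization of (1.3) about it, with zero boundary values for the variations of $T$ and $j$, has only the trivial solution (up to a constant in $\mathfrak p$).

### 1.2. Previous results

To my knowledge, the best result on (1.1) is that of Esposito, Guo, Marra and Wu [1, 2]. They assume that $T_w$ is nearly constant, with $\|\nabla T_w\|_{W^{3,\infty}}$ small. They construct a nonnegative solution such that

- $F-M=O(\varepsilon)$ in weighted $L^2$ and $L^6$;
- $F-M=O(\varepsilon^{1/2})$ in weighted $L^\infty$;
- $\int vF\,dv=\varepsilon j+O(\varepsilon^{3/2})$ in $L^2$.

Their remainder has the same order as the first-order term, so the first-order temperature is not identified.

When $\nabla T_w=O(\varepsilon)$, the limit is the Navier–Stokes–Fourier system [4]. In that regime $L^\infty$ convergence of the first-order term is known in convex domains [5]; the obstruction in nonconvex domains is discussed in [6]. For the slab, which has no thermal creep, see [7]. For small temperature differences in the slab, [8] obtains an $O(\varepsilon^{1+\alpha})$ remainder in $L^\infty$.

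### 1.3. New results

Below, $K(y,\eta,v)$ is the classical Knudsen layer of §2.3. We write $K_\varepsilon=\mathbf 1_{d\le\sqrt\varepsilon}K(\bar x,d/\varepsilon,v)$ and $j_K=\int vK_\varepsilon\,dv$. The pair $(T_1,j_1)$ is the smooth, $\varepsilon$-independent solution of the linearized ghost system specified in §3.

**Theorem 1.** Let $(T,j)$ be any nondegenerate solution of (1.3)–(1.4). Fix $T_*>\max T$ and put
$$\mu_*=e^{-|v|^2/2T_*},\qquad m=M+\varepsilon^4\mu_*,\qquad W=m^{3/4}.$$
There are $\alpha,c,C,\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, problem (1.1) has a solution $F^\varepsilon\ge0$ with the following properties.

**(a)** $|F^\varepsilon-M|\le C\varepsilon W$ almost everywhere.

**(b)** The remainder $R^\varepsilon=F^\varepsilon-M-\varepsilon(F_1+T_1\chi M+K_\varepsilon)$ satisfies
$$|R^\varepsilon|\le C\Big(\varepsilon^{1+\alpha}+\frac{\varepsilon^2}{\varepsilon+d+|v\cdot n|}\Big)W,\qquad \|m^{-1/2}R^\varepsilon\|_{L^2}\le C\varepsilon^{3/2}|\log\varepsilon|^{1/2}.$$

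**(c)** The rescaled mass flux $j^\varepsilon=\varepsilon^{-1}\int vF^\varepsilon dv$ satisfies
$$\|j^\varepsilon-j-j_K\|_{L^\infty}\le C\varepsilon^\alpha,\qquad \|j^\varepsilon-j-j_K-\varepsilon j_1\|_{L^2}\le C\varepsilon^{3/2}|\log\varepsilon|^{1/2}.$$

**(d)** If $F'$ solves (1.1), $|F'-F^\varepsilon|\le cW$ and $\|\langle v\rangle^{1/2}m^{-1/2}(F'-F^\varepsilon)\|_{L^3_xL^2_v}\le c\varepsilon$, then $F'=F^\varepsilon$.

By (b), the rate in (a) is optimal whenever $T$ is not constant.

Call a smooth $T_w>0$ *admissible* if (1.3)–(1.4) has a nondegenerate solution.

**Theorem 2.**

1. In any $\Omega$, the admissible data contain the constants and are open, among smooth data, in the $H^{3/2}(\partial\Omega)$ topology.
2. In any shell between two concentric spheres, the datum equal to $1$ on one sphere and $\vartheta$ on the other is admissible for all $\vartheta$ outside a discrete subset of $(0,\infty)$.
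3. For every smooth $T_0>0$ on $\mathbb S^2$, the datum $T_w(x)=T_0(x/|x|)$ is admissible in $\{1<|x|<1+\delta\}$ for all sufficiently small $\delta$.

Part 1 covers the smooth data of [1]. Parts 2 and 3 give unconditional results with arbitrarily large temperature ratio and arbitrarily large tangential variation.

We assume smooth data, whereas [1] is stated for $C^3$ domains and $T_w\in W^{4,\infty}$. We do not claim that every $T_w$ is admissible; that is a question about the fluid system alone.

### 1.4. Method and credit

The energy estimate contains a term of size $\varepsilon^{-1}$ that couples the momentum and the temperature of the remainder. We show that the momentum gains a full power of $\varepsilon$, which makes this term compact. Nondegeneracy then replaces smallness.

Dual Stokes test functions, a dual boundary layer and Hardy's inequality are ideas from [1]. Here they are applied to test fields that are only $H^2$. The weight $m$, which removes any restriction on the temperature ratio, is a Hilbert-space version of Caflisch's splitting [13]. We also use the $L^2$–$L^6$–$L^\infty$ method [3, 4, 14], reciprocity for second-order slip coefficients as in [15], and a small gain of regularity in the spirit of Meyers [16].

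**Conventions.** Throughout, $\varepsilon$ is small. Constants may depend on $\Omega,T,j,T_*$ but not on $\varepsilon$, and $c>0$ may decrease from line to line. We write $f=\mathcal O(g)$ if, for each $a<1$, we have $|f|\le C_agM^a$ for all small $\varepsilon$. "Even", "odd" and "radial" refer to $v$.

Solutions $G$ of kinetic equations satisfy $G\in WL^\infty$ and $v\cdot\nabla G\in\langle v\rangle WL^\infty$. Traces, Green's formula and integration along characteristics are therefore available.

## 2. Preliminaries

### 2.1. The linearized ghost system

We repeatedly use the identities
$$\int Mv\otimes v=I,\qquad\int M\chi\,v\otimes v=0,\qquad \int Mv_iv_j\hat B_{kl}=\lambda\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\tag{2.1}$$
where $\lambda=\lambda_0T^{3/2}>0$. The operator $Q$ commutes with $O(3)$. Also, $\int\hat Bg\,dv=0$ if $g$ is odd, radial, or in $\ker\mathcal L$.

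We have $\Sigma=\int\hat B[Q(F_1,F_1)-v\cdot\nabla F_1]\,dv$. By isotropy and scaling, this is $-2\lambda(Dj)^\circ+c_1T(\nabla^2T)^\circ$ plus a quadratic form in $(j,\nabla T)$ with coefficients analytic in $T$. Moreover,
$$\operatorname{div}(T\nabla^2T)=\nabla\operatorname{div}(T\nabla T)-\operatorname{div}(\nabla T\otimes\nabla T).$$
Hence $\operatorname{div}\Sigma=-\operatorname{div}(2\lambda Dj-N)$ plus a gradient, where $N=N(T;j,\nabla T)$ is again such a quadratic form.

Let $V=\{\psi\in H_0^1:\operatorname{div}\psi=0\}$. The linearized system for the variations $(\theta,w)$ of $(T,j)$ is $\operatorname{div}w=0$ together with
$$\Delta(\kappa\theta)=\tfrac52\operatorname{div}(Tw+\theta j),\qquad \int\big(2\lambda Dw-\ell(\theta,\nabla\theta,w)\big):\nabla\psi=0\quad(\psi\in V).\tag{2.2}$$
Here $\ell$ is linear with smooth coefficients.

We use standard Laplace and Stokes theory [17, 18]. In particular, for every $f\in L^2$ there are $\psi\in H^2\cap V$ and $q\in H^1$ with
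$$\operatorname{div}(2\lambda D\psi)+\nabla q=f,\qquad\|\psi\|_{H^2}+\|q\|_{H^1}\lesssim\|f\|_{L^2}.\tag{2.3}$$
Solutions of (2.2) in $H_0^1\times V$ are smooth, by using the two equations alternately. The operator $(H^2\cap H_0^1)\times V\to L^2\times V'$ defined by (2.2) is a compact perturbation of an isomorphism. Nondegeneracy therefore means that it is invertible. In that case the linearized system is uniquely and smoothly solvable for all smooth boundary values with $\int_{\partial\Omega}w\cdot n=0$.

### 2.2. The collision operator

We recall the classical facts [19]. The operator $L$ is self-adjoint in $L^2(M\,dv)$, with kernel $\operatorname{span}\{1,v,|v|^2\}$. On the orthogonal complement, $\int M\phi L\phi\ge c\int\langle v\rangle M\phi^2$. Also $\mathcal L=\nu-\mathcal K$, where $\nu\simeq\langle v\rangle$ is Lipschitz and $\mathcal K$ has kernel $k_+-k_-$:
$$k_+=C_1T^{-3/2}|v-u|^{-1}e^{-(v\cdot e)^2/2T},\qquad k_-=C_2|v-u|M(v),\qquad e=\frac{v-u}{|v-u|}.$$

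Note that $|v|^2-|u|^2=(v\cdot e)^2-(u\cdot e)^2$ and $|v-u|=v\cdot e-u\cdot e$. Thus, for $g=e^{-\sigma|v|^2}$ with any $0<\sigma<1/(2T)$,
$$(k_++k_-)\frac{g(u)}{g(v)}\lesssim k_0(v-u),\qquad k_0(z)=|z|^{-1}e^{-c|z|^2}.\tag{2.4}$$
The same bound holds for a positive combination of two such Gaussians, uniformly in the coefficients. We also have
$$|\nabla_vk_\pm|\lesssim\langle v\rangle^2(1+|v-u|^{-1})k_\pm,\qquad \int k_0(v-u)f(u_3)\,du\lesssim\int e^{-c(t-v_3)^2}f(t)\,dt\quad(f\ge0).\tag{2.5}$$

By these bounds, $\nu^{-1}\mathcal K$ is compact on $gL^\infty$. For $1/(4T)<\sigma<1/(2T)$, the Fredholm alternative shows that $\mathcal L_T+\mathcal P_T$ is an isomorphism from $gL^\infty$ onto $\langle v\rangle gL^\infty$. It depends smoothly on $T$, because $Q$ maps $gL^\infty\times gL^\infty$ boundedly into $\langle v\rangle gL^\infty$.

Consequently $M\hat A$, $M\hat B$, $F_1$, $F_2$, $F_3$ and all their $x$-derivatives are $\mathcal O(1)$. Writing $\nu G=\mathcal LG+\mathcal KG$ and using (2.5), we see that $\nabla_v(M\hat A)$ and $\nabla_v(M\hat B)$ are $\mathcal O(1)$ too.

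### 2.3. Half-space problems

First take $T=1$ and write $\mu=M_1$. We use the following known result, which is [12, Theorem 1.5] with zero source; see also [11].

> Suppose $|f|\lesssim\langle v\rangle^{-3}\mu^{1/2}$ and $\int v_3f\,dv=0$. There are unique constants $b_1,b_2,\theta$ and a unique solution of $v_3\partial_\eta K+\mathcal L_1K=0$ on $\eta>0$ with $|K|\lesssim e^{-c\eta}\langle v\rangle^{-3}\mu^{1/2}$ such that $f+\mu(b_1v_1+b_2v_2+\theta\chi)+K(0,\cdot)$ satisfies the diffuse reflection condition on $v_3>0$.

The flux $\int v_3K\,dv$ is constant in $\eta$, hence zero. Write $f\preceq g$ if $|f|\le C_ae^{-c\eta}\mu^ag$ for every $a<1$.

**Lemma 3.** If $|f|+|\nabla f|\le C_a\mu^a$ for every $a<1$, then $K$ is locally Lipschitz on $\{\eta>0\}$, and
$$K\preceq1,\qquad\nabla_{\eta,v}K\preceq(\eta+|v_3|)^{-1}.$$

*Proof.* Put $U=\mathcal KK$. Let $t=\eta/v_3$ for $v_3>0$ and $t=\infty$ for $v_3<0$. Then
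$$K=\mathbf 1_{v_3>0}e^{-\nu t}K(0,v)+\int_0^te^{-\nu s}U(\eta-sv_3,v)\,ds.\tag{2.6}$$
For $v_3>0$, $K(0,v)$ satisfies the same bounds as $f$. Choose $c$ with $c|v_3|\le\nu/2$.

For $\tau>0$ and $1/2<a<1$, let $A_\tau<\infty$ be the supremum of $e^{c\eta}|K|/(\mu^a+\tau\mu^{1/2})$. By (2.4) and (2.6), this quotient is at most $C+CA_\tau/\langle v\rangle$. For bounded $v$ it is bounded independently of $\tau$. Hence $A_\tau\le C_a$, and letting $\tau\to0$ gives $K\preceq1$.

The equation gives $\partial_\eta K\preceq|v_3|^{-1}$. Thus $K(\eta+r)-K(\eta)\preceq r^{1/2}|v_3|^{-1/2}$ for $r>0$. By (2.5), $U(\eta+r)-U(\eta)\preceq r^{1/2}$ and $\nabla_vU\preceq1$. From (2.6),
$$v_3\partial_\eta K=U-\nu K=\mathbf 1_{v_3>0}e^{-\nu t}\big(U(\eta)-\nu K(0)\big)+\int_0^t\nu e^{-\nu s}\big(U(\eta)-U(\eta-sv_3)\big)ds\preceq\Big(\frac{|v_3|}\eta\Big)^{1/2}.$$
Using (2.5) again gives $\partial_\eta U\preceq\eta^{-1/2}$.

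Now differentiate (2.6) in $\eta$ or $v$. The terms containing $e^{-\nu t}$ are $\preceq(\eta+|v_3|)^{-1}$. The others are
$$\preceq1+\int_0^te^{-cs}(\eta-sv_3)^{-1/2}ds\lesssim1+(\eta+|v_3|)^{-1/2}.$$
Finally, for $\eta>0$, $K$ tends to $U/\nu$ from both sides of $v_3=0$, so it has no jump there. ∎

For $y\in\partial\Omega$, let $O(y)$ be a locally smooth rotation taking $-n$ to $e_3$. The substitution $(\eta,v)\mapsto(\eta/T_w,Ov/\sqrt{T_w})$ reduces
$$-(v\cdot n)\partial_\eta K+\mathcal L_{T_w}K=0\tag{2.7}$$
to the case above. On $\partial\Omega$ we use $M_{T_w}$ in place of $\mu$ in the definition of $\preceq$. By uniqueness, solutions inherit the tangential symmetries of their data.

**The Knudsen layer.** The data $-\mu\hat A_i$ give constants $\beta_0,\beta_1$ and a solution $K(y,\eta,v)$ of (2.7) with the following property. If (1.4) holds and
$$T_1=\beta_1T_w\,\partial_nT\quad\text{on }\partial\Omega,\tag{2.8}$$
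then $F_1+T_1\chi M+K(y,0,\cdot)$ satisfies the diffuse reflection condition.

**The dual layer.** The data $\mu\hat B_{13}$ and $\mu\hat B_{23}$, followed by $v\mapsto-v$ and division by the Maxwellian, give a constant $\beta_2$ and a function $\mathbf k(y,\eta,v)$ with values in the tangent plane. They are such that
$$Z=(\beta_2T_w-\eta)\Pi v+\Pi\hat Bn+\mathbf k$$
satisfies
$$(v\cdot n)\partial_\eta Z+L_{T_w}Z=0,\qquad Z|_{\eta=0}=0\ \text{ for }v\cdot n>0.\tag{2.9}$$
The function $\mathbf k$ solves the same differential equation. Both $\mathbf k$ and $Z$ are *tangentially odd*, meaning odd under $\Pi v\mapsto-\Pi v$.

Locally in $y$, all these functions are finite sums of the form
$$\sum_ic_i(y)\,g_i\big(\eta/T_w,\ Ov/\sqrt{T_w}\big)\tag{2.10}$$
with smooth $c_i$ and fixed profiles $g_i$. Lemma 3 therefore gives, for $f=K$ and $f=M_{T_w}\mathbf k$,
$$f\preceq1,\qquad\nabla_{y,\eta}f\preceq\frac1{\eta+|v\cdot n|},\qquad f(\eta+\varepsilon)-f(\eta)\preceq\frac{\varepsilon}{\varepsilon+\eta+|v\cdot n|}.\tag{2.11}$$

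By self-adjointness, $\int(v\cdot n)gZ\,dv$ is independent of $\eta$ whenever $g$ solves (2.7). Take $g=K(\eta+\varepsilon)-K(\eta)$, and then $g=M\,b\cdot v$ with $b\in\mathbb R^3$. Letting $\eta\to\infty$ and using (2.1), we get
$$\int(v\cdot n)\big(K(\varepsilon)-K(0)\big)Z(0)\,dv=0,\qquad\int(v\cdot n)M(b\cdot v)Z(0)\,dv=\lambda\Pi b.\tag{2.12}$$

## 3. The approximate solution

Fix a smooth cutoff $0\le\zeta\le1$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For a layer profile $f$, put
$$f^\varepsilon(x,v)=\zeta(d/\sqrt\varepsilon)\,f(\bar x,d/\varepsilon+\varepsilon,v),\qquad\omega=\frac{\mathbf 1_{d\le2\sqrt\varepsilon}\,e^{-cd/\varepsilon}}{\varepsilon+d/\varepsilon+|v\cdot n|}.$$
The shift by $\varepsilon$ removes the grazing singularity and preserves the half-space equation. Direct integration gives, for functions $\varphi(x)$,
$$\iint\omega^2\varphi^2e^{-c|v|^2}\lesssim\varepsilon|\log\varepsilon|\sup_{t\le2\sqrt\varepsilon}\|\varphi\|^2_{L^2(\{d=t\})},\qquad\int_\gamma\omega^2\varphi^2e^{-c|v|^2}d\gamma\lesssim|\log\varepsilon|\,\|\varphi\|^2_{L^2(\partial\Omega)}.\tag{3.1}$$

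**Choice of $(T_1,j_1)$.** Let $F_1'(\theta,w)$ be the derivative of $F_1$ with respect to $(T,j)$ in the direction $(\theta,w)$. Put
$$E_1=T_1\chi M,\qquad E_2=\tfrac12T_1^2\partial_T^2M+F_1'(T_1,j_1)+c_\varepsilon M,$$
with a constant $c_\varepsilon$ chosen below. Prescribe $T_1$ on $\partial\Omega$ by (2.8). With all interior fields evaluated at $y$, set
$$s=2Q\big(F_1+(T_1-\eta\,\partial_nT)\chi M,\ K\big)+Q(K,K)-\Pi v\cdot\nabla_yK.$$
Then $s\preceq(\eta+|v\cdot n|)^{-1}$. We require, at each $y\in\partial\Omega$,
$$\int_0^\infty\!\!\int s\,\phi\,dv\,d\eta+\int(v\cdot n)(F_2+E_2)\,\phi|_{\eta=0}\,dv=0\qquad\text{for }\phi=1\text{ and }\phi=Z.\tag{3.2}$$

The terms of $E_2$ that are not yet known on $\partial\Omega$ are $c_\varepsilon M$, $-M(\hat A\cdot n)\partial_nT_1$ and $Mj_1\cdot v$. The first two are tangentially even and carry no mass flux, so they drop out of (3.2). By (2.12), the third contributes $j_1\cdot n$ for $\phi=1$ and $\lambda\Pi j_1$ for $\phi=Z$.

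Thus (3.2) determines $j_1$ on $\partial\Omega$. This boundary value is smooth, because the integrands have the form (2.10). Its normal component is
$$j_1\cdot n=-\int_0^\infty\!\!\int s\,dv\,d\eta=\operatorname{div}_{\partial\Omega}\int_0^\infty\!\!\int vK\,dv\,d\eta.$$
The last field is tangential, so $\int_{\partial\Omega}j_1\cdot n=0$. By §2.1, the linearized ghost system has a smooth solution $(T_1,j_1,\mathfrak p_1)$ with these boundary values.

**Definition of $F_a$.** Let $\mathcal F$ be the sum $M+\varepsilon F_1+\varepsilon^2F_2+\varepsilon^3F_3$ built by (1.2) from the fields $(T+\varepsilon T_1,\ j+\varepsilon j_1,\ \mathfrak p+\varepsilon\mathfrak p_1+c_\varepsilon)$. Put $F_a=\mathcal F+\varepsilon K^\varepsilon$. Then
$$\Lambda(F_a)=1+\varepsilon^2\Big(c_\varepsilon+\frac1{|\Omega|}\int(\mathfrak p+\varepsilon\mathfrak p_1)\Big)+\varepsilon\Lambda(K^\varepsilon),$$
and $\Lambda(K^\varepsilon)=O(\varepsilon)$. We can therefore choose $c_\varepsilon=O(1)$ so that $\Lambda(F_a)=1$. By construction,
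$$F_a=M+\varepsilon(F_1+E_1+K^\varepsilon)+\varepsilon^2(F_2+E_2)+\mathcal O(\varepsilon^3),\qquad\int vF_a=\varepsilon j+\varepsilon^2j_1+\varepsilon\int vK^\varepsilon.\tag{3.3}$$

Let $S_a=Q(F_a,F_a)-\varepsilon v\cdot\nabla F_a$, and let $r_a=M_w\mathcal JF_a-F_a$ on $\gamma_-$.

**Lemma 4.** We have $S_a=S_{\rm int}+S_{\rm lay}$, where
$$S_{\rm int}=\mathcal O(\varepsilon^4),\qquad\int vS_{\rm int}\,dv=O(\varepsilon^5),\qquad S_{\rm lay}=\varepsilon^2s^\varepsilon+\mathcal O(\varepsilon^3\omega)=\mathcal O(\varepsilon^2\omega).$$
Moreover,
$$r_a=(M_w\mathcal J-1)\big[\varepsilon(K(\varepsilon)-K(0))+\varepsilon^2(F_2+E_2)\big]+\mathcal O(\varepsilon^3)=\mathcal O(\varepsilon^2\omega).$$

*Proof.* Let $S_{\rm int}=Q(\mathcal F,\mathcal F)-\varepsilon v\cdot\nabla\mathcal F$. Evaluate all terms at the perturbed fields. Then (1.2) and $\mathcal LF_1=-v\cdot\nabla M$ give
$$-S_{\rm int}=\varepsilon^2\mathcal P(v\cdot\nabla F_1)+\varepsilon^3\mathcal P(v\cdot\nabla F_2)+\varepsilon^4v\cdot\nabla F_3+\text{collision terms of size }\mathcal O(\varepsilon^4).$$
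The perturbed fields solve (1.3) up to $O(\varepsilon^2)$, so the first two terms are $\mathcal O(\varepsilon^4)$ and $\mathcal O(\varepsilon^5)$. The first and third terms are even, and collision terms carry no momentum. This proves the claims on $S_{\rm int}$.

For $d\le\sqrt\varepsilon$ and $\eta=d/\varepsilon+\varepsilon$, equation (2.7) gives
$$S_{\rm lay}=2\varepsilon Q(\mathcal F-M_{T_w(\bar x)},K)+\varepsilon^2Q(K,K)-\varepsilon^2\big((v\cdot\nabla)\bar x\big)\cdot\nabla_yK.$$
Now use $\nabla\bar x=\Pi+O(d)$ and
$$\mathcal F-M_{T_w(\bar x)}=\varepsilon\big[F_1+(T_1-\eta\,\partial_nT)\chi M\big](\bar x)+\mathcal O(\varepsilon^2(1+\eta)^2).$$
For $d\ge\sqrt\varepsilon$, the factor $e^{-cd/\varepsilon}$ absorbs every power of $\varepsilon$. The formula for $r_a$ follows from (2.8), (2.11) and (3.3). ∎

## 4. The weight and the basic estimate

### 4.1. Norms

We always write $G=mh$ and $J=\int vG\,dv$. Define
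$$|h|_m^2=\int\langle v\rangle mh^2dv,\qquad\|h\|_p=\big\||h|_m\big\|_{L^p(\Omega)},\qquad\|h\|=\|h\|_2,$$
$$|S|_*^2=\int\frac{S^2}{\langle v\rangle m}dv,\qquad\|S\|_*=\big\||S|_*\big\|_{L^2(\Omega)},\qquad|G|_\gamma^2=\int_\gamma\frac{G^2}m\,d\gamma,\qquad\|G\|_W=\Big\|\frac GW\Big\|_{L^\infty}.$$
Functions on $\gamma_-$ are extended by zero. Decompose orthogonally in $L^2(M\,dv)$:
$$h=p+b\cdot v+\theta\chi+h^\perp.$$
In the fixed space $\mathcal H=L^2(\langle v\rangle\mu_*^{-1}dx\,dv)$ we have
$$\|G\|_{\mathcal H}\lesssim\|h\|,\qquad\|G-Mh\|_{\mathcal H}\le\varepsilon^2\|h\|,\qquad\text{and so}\quad\|J-b\|_{L^2}\lesssim\varepsilon^2\|h\|.\tag{4.1}$$
Test functions $\phi$ with $M\phi=\mathcal O(1)$ grow more slowly than every $e^{\tau|v|^2}$, $\tau>0$. They can therefore be paired with elements of $\mathcal H$, whatever the temperature ratio.

**Lemma 5.** Uniformly in $x$ and $\varepsilon$,
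$$|v\cdot\nabla m|\lesssim|\log\varepsilon|\langle v\rangle m,\qquad\int h\,\mathcal L(mh)\,dv\ge c|h^\perp|_m^2-C\varepsilon^4|h|_m^2,\tag{4.2}$$
$$|Q(G,G')|_*\lesssim|h|_m|h'|_m,\qquad\|\langle v\rangle^{-1}Q(G,G')\|_W\lesssim\|G\|_W\|G'\|_W.\tag{4.3}$$
The bounds (4.3) also hold with $\mu_*$ in place of $m$.

*Proof.* We have $|v\cdot\nabla m|\lesssim\langle v\rangle^3M$. For $|v|^2\ge C|\log\varepsilon|$ we also have $\langle v\rangle^2M\lesssim\varepsilon^4\mu_*$. This gives the first bound.

By (2.4) with $g=\mu_*^{1/2}$,
$$\int h\mathcal L(\mu_*h)\ge\int(\nu-C)\mu_*h^2\ge c\int\langle v\rangle\mu_*h^2-C\int Mh^2.$$
Multiply by $\varepsilon^4$ and add $\int h\mathcal L(Mh)\ge c\int\langle v\rangle M(h^\perp)^2$. This proves (4.2).

For a collision $(v,u)\to(v',u')$, conservation of energy and $M\lesssim\mu_*$ give $m(v')m(u')\lesssim m(v)\mu_*(u)$. This implies the $W$-bound. With $Q^+$ the gain term and $\mathsf q$ the collision kernel, Cauchy–Schwarz gives
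$$Q^+(G,G')^2\lesssim\langle v\rangle m(v)\iint\mathsf q\,m(v')m(u')\big[h(v')^2h'(u')^2+h'(v')^2h(u')^2\big].$$
Divide by $\langle v\rangle m$, integrate, and change to pre-collisional variables. The loss terms are immediate. ∎

The main norm is
$$\|h\|_Y=\inf\big\{\|(\theta_0,b_0)\|_{H^1}+\varepsilon^{-1}\|h_1\|\ :\ h=h_0+h_1,\ \ h_0=\theta_0\chi+b_0\cdot v,\ \ (\theta_0,b_0)\in H_0^1\big\}.$$
Its rescaled dual is $\|S\|_{Y^*}=\varepsilon^{-2}\sup\{\iint S\phi:\|\phi\|_Y\le1\}$. The definitions and Hardy's inequality give
$$\varepsilon^{-1}\big(\|p\|_{L^2}+\|h^\perp\|\big)+\Big\|\frac h{d+\varepsilon}\Big\|\lesssim\|h\|_Y,\qquad\varepsilon^{-1}\|S\|_*\le\|S\|_{Y^*}\lesssim\varepsilon^{-2}\|(d+\varepsilon)S\|_*.\tag{4.4}$$
If $S$ is a collision term, then $\|S\|_{Y^*}=\varepsilon^{-1}\|S\|_*$. In particular,
$$\|Q(F_a-M,G)\|_{Y^*}\lesssim\|h\|.\tag{4.5}$$

### 4.2. A Gårding inequality

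**Proposition 6.** If $\varepsilon v\cdot\nabla G+\mathcal LG=S$, and $G=M_w\mathcal JG+r$ on $\gamma_-$, then
$$\|h\|_Y+\varepsilon^{-1/2}|G|_\gamma\lesssim\mathsf R:=\|S\|_{Y^*}+\varepsilon^{-1/2}|r|_\gamma+\varepsilon^{-1}\|J\|_{H^{-1}}+\varepsilon^{-1}|\Lambda(G)|+\|h\|.$$

*Proof.* On $\gamma$, put $z=\mathcal JG$ and $\tilde G=G-zM_w$. Write $|z|$ for the $L^2(\partial\Omega)$ norm, and let
$$\mathsf D=\varepsilon^{-1}\|h^\perp\|+\varepsilon^{-1/2}|\tilde G|_\gamma.$$

*Step 1: $\|h\|_Y\lesssim\mathsf D+\mathsf R$.* Green's formula reads
$$\iint G\,v\cdot\nabla\phi=\int_\gamma G\phi\,v\cdot n+\varepsilon^{-1}\iint(GL\phi-S\phi).\tag{4.6}$$
Take $\phi=\varphi\cdot v$ with $\varphi\in H_0^1$. By (2.1) and (4.1), $\|\nabla p\|_{H^{-1}}\lesssim\varepsilon(\mathsf D+\mathsf R)$. The mean of $p$ is $\Lambda(G)+O(\varepsilon^2\|h\|)$. Nečas' inequality [18] therefore gives $\|p\|_{L^2}\lesssim\varepsilon(\mathsf D+\mathsf R)$.

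Next take $\phi=\frac25T^2(\varphi\cdot v)\chi$ with an arbitrary vector field $\varphi\in H^1$. Also take $\phi=(2T)^{-1}\varphi:B$ with an arbitrary symmetric traceless $\varphi\in H^1$. We use
$$\int M\chi^2v\otimes v=\frac5{2T^2}I,\qquad\int Mv_1^2v_2^2=T.$$
In the two cases the left side of (4.6) is $\int\theta\operatorname{div}\varphi$ and $\int b\cdot\operatorname{div}\varphi$ respectively, up to an error
$$O\big(\|h\|\|\varphi\|_{L^2}+(\|h^\perp\|+\varepsilon^2\|h\|)\|\nabla\varphi\|_{L^2}\big).$$
In both cases $\int M_w\phi\,v\cdot n\,dv=0$, so $G$ can be replaced by $\tilde G$ in the boundary term. The trace inequality gives $\varepsilon^{1/2}\|\varphi\|_{L^2(\partial\Omega)}\lesssim\|\varphi\|_{L^2}+\varepsilon\|\nabla\varphi\|_{L^2}$. Hence both integrals are bounded by
$$C(\mathsf D+\mathsf R)\big(\|\varphi\|_{L^2}+\varepsilon\|\nabla\varphi\|_{L^2}\big).$$

Extend $U=(\theta,b)$ by zero to $\mathbb R^3$. The symmetric traceless part of $\xi\otimes\hat b$ has squared norm at least $\frac12|\xi|^2|\hat b|^2$. By duality,
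$$\int\frac{|\xi|^2}{1+\varepsilon^2|\xi|^2}|\hat U|^2d\xi\lesssim(\mathsf D+\mathsf R)^2.$$
Let $U_{\rm lo}$ be the part of $U$ with frequencies $|\xi|\le1/\varepsilon$. Then
$$\|\nabla U_{\rm lo}\|_{L^2}+\varepsilon^{-1}\|U-U_{\rm lo}\|_{L^2}\lesssim\mathsf D+\mathsf R.$$
In particular, $U_{\rm lo}$ is $O(\varepsilon(\mathsf D+\mathsf R))$ in $L^2(\mathbb R^3\setminus\Omega)$. Integrating along normals gives the same bound in $L^2(\{d<2\varepsilon\})$. Choosing $(\theta_0,b_0)=(1-\zeta(d/\varepsilon))U_{\rm lo}$ proves the claim.

*Step 2: $\varepsilon^{-1/2}|z|\lesssim\|h\|_Y+\mathsf R$.* Multiply the equation by $G\,\zeta(d/\varepsilon)(v\cdot n)\mathbf 1_{|v|\le1}$ and integrate. By (4.4),
$$\varepsilon\int_{\partial\Omega}\int_{|v|\le1}G^2(v\cdot n)^2\lesssim\|\mathbf 1_{d<2\varepsilon}h\|^2+\|S\|_*^2\lesssim\varepsilon^2(\|h\|_Y+\mathsf R)^2.$$
Now restrict the integral to $\gamma_-$, where $G=zM_w+r$.

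*Step 3: energy.* Multiplying the equation by $h$ gives
$$\frac\varepsilon2\int_\gamma\frac{G^2}mv\cdot n+\iint h\mathcal LG=\iint Sh-\frac\varepsilon2\iint h^2\,v\cdot\nabla M.$$
On $\gamma$, the function $M_w^2/m$ is even, $M_w=\sqrt{2\pi T_w}(m-\varepsilon^4\mu_*)$, $\mathcal J\tilde G=0$, and $\tilde G=r$ on $\gamma_-$. Expanding $G=\tilde G+zM_w$ therefore gives
$$\int_\gamma\frac{G^2}mv\cdot n\ge\tfrac12|\tilde G|_\gamma^2-C\big(|r|_\gamma^2+|z||r|_\gamma+\varepsilon^4|z|^2\big).$$
By parity, (2.1) and (4.2),
$$\iint h^2\,v\cdot\nabla M=5\int T^{-2}\theta\,b\cdot\nabla T+O\big(\|h\|\|h^\perp\|+|\log\varepsilon|\|h^\perp\|^2\big).$$
Write $\theta=\theta_0+\theta_1$ with $\|\theta_0\|_{H_0^1}+\varepsilon^{-1}\|\theta_1\|_{L^2}\lesssim\|h\|_Y$. By (4.1), the first term on the right is $O(\varepsilon\mathsf R\|h\|_Y)$.

Divide the energy identity by $\varepsilon^2$, and use (4.2) and Steps 1–2. We obtain
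$$\mathsf D^2\lesssim\mathsf R(\mathsf D+\mathsf R)+\varepsilon|\log\varepsilon|\,\mathsf D^2.$$
Hence $\mathsf D\lesssim\mathsf R$, which proves the proposition. ∎

## 5. The uniform linear estimate

Consider the problem
$$\varepsilon v\cdot\nabla G-2Q(F_a,G)=S,\qquad G=M_w\mathcal JG+r\ \text{ on }\gamma_-.\tag{5.1}$$
Put
$$\|G\|_X=\|h\|_Y+\varepsilon^{-1}\|J\|_{L^2},\qquad G=\theta\chi M+\varepsilon G_1,\qquad w=\varepsilon^{-1}J=\int vG_1\,dv.$$
By (4.1) and (4.4),
$$\|h-\theta\chi\|\lesssim\varepsilon\|G\|_X,\qquad\|G_1-M\,w\cdot v\|_{\mathcal H}\lesssim\|h\|_Y.\tag{5.2}$$

### 5.1. The dual identity

Let $\psi\in H^2\cap V$, $q\in H^1$ and $\mathbf a=(n\cdot\nabla)\psi$. On $\partial\Omega$, $\mathbf a$ is tangential and $\nabla\psi:\hat B=\mathbf a\cdot\hat Bn$. Define
$$\Phi_1=\nabla\psi:\hat B+q+\beta_2T\,\mathbf a\cdot v,\qquad\Phi=\psi\cdot v+\varepsilon\Phi_1+\varepsilon\,\mathbf a\cdot\mathbf k^\varepsilon,$$
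$$\mathfrak S(\psi,q)=\varepsilon^{-3}\Big(\iint S\Phi+\varepsilon\int_{\gamma_-}r\Phi\,d\gamma\Big),$$
$$\mathcal I(\theta,G_1;\psi,q)=\iint G_1\,v\cdot\nabla\Phi_1+2\iint\big[Q(F_1+E_1,G_1)+Q(F_2,\theta\chi M)\big]\,\nabla\psi:\hat B.$$
The form $\mathcal I$ is independent of $\varepsilon$. It is bounded for $(\theta,G_1)\in L^2\times\mathcal H$ and $(\psi,q)\in H^2\times H^1$.

**Lemma 7.** Solutions of (5.1) satisfy
$$|\mathcal I+\mathfrak S|\lesssim\varepsilon^{1/4}\big(\|G\|_X+\varepsilon^{-1/2}|G|_\gamma\big)\|\psi\|_{H^2}+\|h\|_Y\|e^{-cd/\varepsilon}\nabla^2\psi\|_{L^2}.$$

*Proof.* On $\gamma$ we have
$$\Phi=\varepsilon q+\varepsilon\,\mathbf a\cdot\big(Z(0)+\mathbf k(\varepsilon)-\mathbf k(0)\big).\tag{5.3}$$
The second term is tangentially odd, and $Z(0)=0$ on $\gamma_+$. The boundary condition therefore gives
$$\int_\gamma G\Phi\,v\cdot n=-\int_{\gamma_-}r\Phi\,d\gamma+\varepsilon\int_{\gamma_+}G\,\mathbf a\cdot(\mathbf k(\varepsilon)-\mathbf k(0))\,d\gamma.$$
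Since $\operatorname{div}\psi=0$, we also have $(L-\varepsilon v\cdot\nabla)(\psi\cdot v+\varepsilon\Phi_1)=-\varepsilon^2v\cdot\nabla\Phi_1$. Testing (5.1) with $\varepsilon^{-3}\Phi$ gives
$$\begin{aligned}\mathfrak S={}&-\varepsilon^{-1}\iint G\,v\cdot\nabla\Phi_1-2\varepsilon^{-2}\iint Q(F_a-M,G)\,(\nabla\psi:\hat B+\mathbf a\cdot\mathbf k^\varepsilon)\\&+\varepsilon^{-2}\iint G\,(L-\varepsilon v\cdot\nabla)(\mathbf a\cdot\mathbf k^\varepsilon)+\varepsilon^{-1}\int_{\gamma_+}G\,\mathbf a\cdot(\mathbf k(\varepsilon)-\mathbf k(0))\,d\gamma.\end{aligned}$$
We treat the four terms in turn. From (4.4) and the trace theorem,
$$\|e^{-cd/\varepsilon}h\|\lesssim\varepsilon\|h\|_Y,\qquad\|e^{-cd/\varepsilon}\nabla\psi\|_{L^2}\lesssim\varepsilon^{1/2}\|\psi\|_{H^2}.$$

*First term.* The part $\theta\chi M$ of $G$ contributes nothing, by parity and (2.1). What remains is $-\iint G_1v\cdot\nabla\Phi_1$.

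*Second term.* Insert (3.3). The contributions containing $K^\varepsilon$ or $\mathbf k^\varepsilon$ are $O(\varepsilon^{1/2}\|h\|_Y\|\psi\|_{H^2})$. The functions $Q(F_1+E_1,\chi M)$ and $Q(E_2,\chi M)$ are sums of odd and radial functions, so they are orthogonal to $\hat B$. What remains is minus the collision part of $\mathcal I$, up to $O(\varepsilon\|G\|_X\|\psi\|_{H^2})$.

*Third term.* The equation for $\mathbf k$, the bounds (2.11) and $|T(x)-T_w(\bar x)|\lesssim d$ give $M(L-\varepsilon v\cdot\nabla)\mathbf k^\varepsilon=\mathcal O(\varepsilon\omega)$. Give half of the exponential factor to $h$ and use (3.1). The term is then bounded by
$$C\|h\|_Y\big(\|e^{-cd/\varepsilon}\nabla\mathbf a\|_{L^2}+\varepsilon^{1/2}|\log\varepsilon|^{1/2}\|\psi\|_{H^2}\big).$$

*Fourth term.* By (2.11) and (3.1), it is $O(|\log\varepsilon|^{1/2}|G|_\gamma\|\psi\|_{H^2})$. ∎

### 5.2. Use of nondegeneracy

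Define the size of the data by
$$\mathcal N(S,r)=\|S\|_{Y^*}+\varepsilon^{-1/2}|r|_\gamma+\sup\big\{|\mathfrak S(\psi,q)|:\|\psi\|_{H^2}+\|q\|_{H^1}\le1\big\}.$$

**Proposition 8.** For small $\varepsilon$, solutions of (5.1) with $\Lambda(G)=0$ satisfy $\|G\|_X\lesssim\mathcal N(S,r)$.

*Proof.* Suppose not. Then there are solutions along a sequence $\varepsilon\to0$ with $\|G\|_X=1$ and $\mathcal N(S,r)\to0$. Proposition 6 and (4.5) give $\varepsilon^{-1/2}|G|_\gamma\lesssim1$.

The functions $\theta$ are within $O(\varepsilon)$ in $L^2$ of a bounded sequence in $H_0^1$. Along a subsequence,
$$\theta\to\bar\theta\in H_0^1\ \text{ strongly in }L^2,\qquad G_1\rightharpoonup\bar G_1\ \text{ in }\mathcal H,\qquad w\rightharpoonup\bar w\ \text{ in }L^2.$$
By (4.1) and (5.2), $\bar G_1\in L^2(\langle v\rangle M^{-1})$. Put $\bar G_0=\bar\theta\chi M$. We first show that $(\bar\theta,\bar w)$ solves (2.2).

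*The structure of $\bar G_1$.* Divide (5.1) by $\varepsilon$ and pass to the limit in distributions:
$$v\cdot\nabla\bar G_0+\mathcal L\bar G_1=2Q(F_1+E_1,\bar G_0).$$
The odd part of this equation is the derivative of the identity $\mathcal LF_1=-v\cdot\nabla M$. An odd element of $\ker\mathcal L$ is determined by its momentum. Hence the odd part of $\bar G_1$ equals $F_1':=F_1'(\bar\theta,\bar w)$. The even part of $\bar G_1$ is radial, because $Q(E_1,\bar G_0)$ is radial.

*Conservation laws.* Lemma 7 with $\psi=0$ gives
$$\int\bar w\cdot\nabla q=0\qquad\text{for all }q\in H^1.\tag{5.4}$$
Test (5.1) with $\phi=\varphi_0\chi+\varphi\cdot v$, where $\varphi_0,\varphi\in C_c^\infty(\Omega)$. This gives $\iint G_1v\cdot\nabla\phi=-\varepsilon^{-2}\iint S\phi\to0$.

Together with (5.4), the choice $\varphi=0$ yields $\operatorname{div}\int v|v|^2F_1'\,dv=0$. This is the first equation of (2.2).

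Since the even part of $\bar G_1$ is radial, $\int v\otimes v\,\bar G_1=\bar pI$ for a scalar $\bar p$. The choice $\varphi_0=0$ shows that $\bar p$ is constant. Then $\Lambda(\bar G_1)=0$ gives $\bar p=0$.

*Momentum.* Fix $\psi\in H^2\cap V$ and take $q=0$. The error in Lemma 7 tends to zero, so $\mathcal I(\bar\theta,\bar G_1;\psi,0)=0$. The term $\beta_2T\mathbf a\cdot v$ drops out because $\bar p=0$. The terms containing $E_1$ or the even part of $\bar G_1$ drop out by symmetry. Thus $\mathfrak m(\bar\theta,\bar w)=0$, where
$$\mathfrak m(\theta,w)=\iint F_1'\,v\cdot\nabla(\nabla\psi:\hat B)+2\iint\big[Q(F_1,F_1')+Q(F_2,\theta\chi M)\big]\nabla\psi:\hat B,\qquad F_1'=F_1'(\theta,w).$$

To identify $\mathfrak m$, take $(\theta,w)\in C_c^\infty$ and differentiate
$$\mathcal LF_2=Q(F_1,F_1)-v\cdot\nabla F_1+\mathcal P(v\cdot\nabla F_1)$$
in this direction. The five conserved moments of $v\cdot\nabla F_1$ vanish at $(T,j)$, so the derivative of the last term lies in $\ker\mathcal L$. Pairing with $\hat B$ gives
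$$\Sigma'=\int\hat B\,\big[2Q(F_1,F_1')+2Q(F_2,\theta\chi M)-v\cdot\nabla F_1'\big]\,dv.$$
Hence $\mathfrak m(\theta,w)=\int\Sigma':\nabla\psi$. By §2.1,
$$\mathfrak m(\theta,w)=\int w\cdot\operatorname{div}(2\lambda D\psi)+\int\ell(\theta,\nabla\theta,w):\nabla\psi.$$
By density, this identity holds on $H_0^1\times L^2$, and in particular for $(\bar\theta,\bar w)$.

Let $\tilde w\in V$ solve $\int2\lambda D\tilde w:\nabla\psi=\int\ell(\bar\theta,\nabla\bar\theta,\bar w):\nabla\psi$ for all $\psi\in V$. By (5.4) and $\mathfrak m(\bar\theta,\bar w)=0$, the difference $\bar w-\tilde w$ is orthogonal to every field $\operatorname{div}(2\lambda D\psi)+\nabla q$. By (2.3), $\bar w=\tilde w\in V$.

So $(\bar\theta,\bar w)$ solves (2.2) with zero boundary values. By nondegeneracy, it vanishes.

*The contradiction.* We now have $\|h\|\to0$, and $w\to0$ strongly in $(H^1)'$. Proposition 6 and (4.5) give $\|h\|_Y\to0$.

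Choose $(\psi,q)$ by (2.3) with $f=w$. By (2.1) and (5.2),
$$\mathcal I=\int w\cdot\big(\operatorname{div}(2\lambda D\psi)+\nabla q\big)+O\big(\|w\|_{(H^1)'}+\|h\|_Y\big).$$
Indeed, every other term involving $w$ pairs it with smooth multiples of $\nabla\psi$, which is bounded in $H^1$. Thus $\mathcal I=\|w\|_{L^2}^2+o(1)$. Lemma 7 gives $\mathcal I\to0$. Hence $\|G\|_X\to0$, a contradiction. ∎

### 5.3. The size of the residual

Put $\delta_\varepsilon=\varepsilon^{3/2}|\log\varepsilon|^{1/2}$.

**Lemma 9.** $\mathcal N(S_a,r_a)\lesssim\delta_\varepsilon$.

*Proof.* Lemma 4, (3.1) and (4.4) give $\|S_a\|_{Y^*}+\varepsilon^{-1/2}|r_a|_\gamma\lesssim\delta_\varepsilon$.

Let $\|\psi\|_{H^2}+\|q\|_{H^1}\le1$. By Lemma 4, $S_{\rm int}$ contributes $O(\varepsilon^2)$ to $\mathfrak S$.

Write $x=y-dn(y)$ and $\eta=d/\varepsilon+\varepsilon$, and put $\Phi_0=q(y)+\mathbf a(y)\cdot Z(y,\eta,v)$. Cauchy–Schwarz along normals gives, in $L^2(\partial\Omega_y)$,
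$$\psi(x)+d\,\mathbf a(y)=O(d^{3/2}),\qquad\nabla\psi(x)-\nabla\psi(y)=O(d^{1/2}),\qquad q(x)-q(y)=O(d^{1/2}).$$
Hence, for $d\le2\sqrt\varepsilon$ and each $\tau>0$,
$$\Big\|\sup_ve^{-\tau|v|^2}|\varepsilon^{-1}\Phi-\Phi_0|\Big\|_{L^2(\partial\Omega)}\lesssim\varepsilon^{1/2}(1+\eta)^2.$$
Also $dx=\varepsilon(1+O(d))\,d\eta\,dS$, and for small $\tau$ we have $\int|s|e^{\tau|v|^2}dv\lesssim e^{-c\eta}(1+|\log\eta|)$. Therefore
$$\varepsilon^{-3}\iint S_{\rm lay}\Phi=\varepsilon\int_{\partial\Omega}\int_0^\infty\!\!\int s\,\Phi_0+O(\varepsilon^{3/2}).$$

In the boundary term, (5.3) and (3.1) allow us to replace $\Phi$ by $\varepsilon\Phi_0(0)$, with an error $O(\varepsilon^2|\log\varepsilon|)$. For any $f(v)$, (2.9) and tangential oddness give
$$\int_{v\cdot n<0}(M_w\mathcal Jf-f)\,\Phi_0(0)\,|v\cdot n|\,dv=\int(v\cdot n)f\,\Phi_0(0)\,dv.$$
By (2.12) and the zero mass flux of $K$, this vanishes for $f=K(\varepsilon)-K(0)$. Thus
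$$\varepsilon^{-2}\int_{\gamma_-}r_a\Phi\,d\gamma=\varepsilon\int_{\partial\Omega}\int(v\cdot n)(F_2+E_2)\Phi_0(0)+O(\varepsilon^2|\log\varepsilon|).$$
The two terms of order $\varepsilon$ cancel by (3.2). ∎

## 6. Supremum bound and solvability

Let
$$[h]=\sup_{x_0\in\bar\Omega}\ \varepsilon^{-3}\int_{\Omega\cap\{|x-x_0|<\varepsilon\}}|h|_m\,dx.$$
Hölder's inequality and $H^1\subset L^6$ give
$$[h]\lesssim\varepsilon^{-1/2}\|h\|_Y.\tag{6.1}$$

**Proposition 10.** Solutions of (5.1) satisfy
$$\|G\|_W\lesssim[h]+\|\langle v\rangle^{-1}S\|_W+\|r\|_W.\tag{6.2}$$
If the last two norms are finite and $\iint S+\varepsilon\int_{\gamma_-}r\,d\gamma=0$, then (5.1) has a unique solution with $\Lambda(G)=0$.

*Proof.* Follow the characteristic $x-\varepsilon sv$ up to its exit time $t_b$ and exit point $x_b$. Define
$$\mathcal Dg=\int_0^{t_b}e^{-\int_0^s\nu}g(x-\varepsilon sv,v)\,ds,\qquad\mathcal Er=e^{-\int_0^{t_b}\nu}r(x_b,v).$$
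By (4.2),
$$e^{-\int_0^s\nu}\,W(x-\varepsilon sv,v)\le e^{-c\langle v\rangle s}W(x,v).\tag{6.3}$$
So $\mathcal D:\langle v\rangle WL^\infty\to WL^\infty$ and $\mathcal E:WL^\infty(\gamma_-)\to WL^\infty$ are bounded uniformly in $\varepsilon$.

On $\gamma_+$, the interior ball condition gives $t_b\ge c(v\cdot n)/(\varepsilon|v|^2)$. Hence the norm of $\mathcal J\mathcal EM_w$ on $L^\infty(\partial\Omega)$ tends to zero with $\varepsilon$. The operator $\varepsilon v\cdot\nabla+\nu$ with diffuse reflection therefore has the uniformly bounded inverse
$$\mathcal R=\mathcal D+\mathcal EM_w(1-\mathcal J\mathcal EM_w)^{-1}\mathcal J\mathcal D.$$
Problem (5.1) becomes
$$G=\mathcal TG+G_{\rm data},\qquad\mathcal T=\mathcal R\big(\mathcal K+2Q(F_a-M,\cdot)\big)=\mathcal{RK}+O(\varepsilon),$$
with $\|G_{\rm data}\|_W\lesssim\|\langle v\rangle^{-1}S\|_W+\|r\|_W$.

The operator $(\mathcal{RK})^2$ is a sum of bounded operators composed with $\mathcal{KDK}$ and $\mathcal{JDK}$. By (2.4) and (6.3), the integrals defining $W^{-1}\mathcal{KDK}G$ and $\mathcal{JDK}G$ are dominated by
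$$C\iint\int_0^{t_b(x,u)}k_0(v-u)\,e^{-c\langle u\rangle s}\,k_0(u-u')\,\frac{|G|}W(x-\varepsilon su,u')\,ds\,du'\,du,$$
with $v=0$ in the second case. For large $R$, consider the region
$$|u|\le R,\qquad|u-v|\ge R^{-1},\qquad R^{-1}\le s\le R,\qquad R^{-1}\le|u-u'|\le R.$$
Its complement contributes $o(1)\|G\|_W$ as $R\to\infty$, uniformly in $\varepsilon$. In the region itself the kernels are bounded, and the substitution $x'=x-\varepsilon su$ has $du\le R^3\varepsilon^{-3}dx'$. That part is therefore at most $C_R[h]$.

Thus $\mathcal T^2=A_0+A_1$, with linear operators satisfying $\|A_0\|\le\frac12$ and $\|A_1G\|_W\lesssim[h]$. This proves (6.2).

For fixed $\varepsilon$, $A_1$ factors through a Hilbert space, so it is weakly compact. On $L^\infty$, a product of two weakly compact operators is compact, by the Dunford–Pettis property. Hence $\mathcal T^{2k}$ is a compact operator plus an operator of norm at most $2^{-k}+k2^{1-k}\|A_1\|$. For large $k$ this is less than one, so $1-\mathcal T$ is Fredholm of index zero.

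Add the rank-one term $\Lambda(G)M$ to the left side of (5.1); the index stays zero. Integrating the modified equation gives
$$\Lambda(G)\iint M=\iint S+\varepsilon\int_{\gamma_-}r\,d\gamma.$$
For zero data we get $\Lambda(G)=0$, and Proposition 8 gives $G=0$. The modified problem is therefore always uniquely solvable. For compatible data its solution has $\Lambda(G)=0$ and solves (5.1). ∎

## 7. Proof of Theorem 1

### 7.1. Existence and uniqueness

On $WL^\infty$ define
$$\|G\|_\sharp=\|G\|_X+\varepsilon^{1/2}\|G\|_W,\qquad\mathsf s(G)=\varepsilon^{-1}\|h\|_3+\|G\|_W.$$
For a decomposition $h=h_0+h_1$ as in the definition of $Y$, we have $|h|_m^6\lesssim|h_0|_m^6+\|G\|_W^4|h_1|_m^2$. Hence
$$\|h\|_6\lesssim\|G\|_\sharp,\qquad\mathsf s(G)\lesssim\varepsilon^{-1}\|G\|_\sharp.\tag{7.1}$$

Let $\mathcal B(G,G')$ be the solution of (5.1) with data $(Q(G,G'),0)$ and $\Lambda=0$. We claim that
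$$\|\mathcal B(G,G')\|_\sharp\lesssim\mathsf s(G)\|G'\|_\sharp+\mathsf s(G')\|G\|_\sharp.\tag{7.2}$$

First, (4.3) gives
$$\|Q(G,G')\|_{Y^*}\lesssim\varepsilon^{-1}\big(\|h\|_3\|h_0'\|_6+\|G\|_W\|h_1'\|\big)\lesssim\mathsf s(G)\|h'\|_Y$$
for a nearly optimal decomposition of $h'$. Next,
$$\mathfrak S=\varepsilon^{-2}\iint Q(G,G')\,(\nabla\psi:\hat B+\mathbf a\cdot\mathbf k^\varepsilon).$$
The radial function $Q(m\theta\chi,m\theta'\chi)$ contributes nothing to this integral. By Hölder's inequality,
$$|\mathfrak S|\lesssim\varepsilon^{-2}\|\nabla\psi\|_{L^6}\big(\|h\|_3\|h'-\theta'\chi\|+\|h'\|_3\|h-\theta\chi\|\big).$$
Now (5.2) and Proposition 8 bound $\|\mathcal B(G,G')\|_X$. Then (4.3), (6.1) and (6.2) bound $\varepsilon^{1/2}\|\mathcal B(G,G')\|_W$. This proves (7.2).

The data $(S_a,r_a)$ are compatible, by Green's formula. Their $W$-norms are $O(\varepsilon)$, because $\omega\le\varepsilon^{-1}$. By Lemma 9 and Propositions 8 and 10, the corresponding solution $G_a$ has $\|G_a\|_\sharp\lesssim\delta_\varepsilon$.

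Since $\delta_\varepsilon/\varepsilon\to0$, the map $G\mapsto G_a+\mathcal B(G,G)$ is a contraction on a ball of radius $C\delta_\varepsilon$. Its fixed point gives a solution $F^\varepsilon=F_a+G$ of (1.1), with
$$\|h\|_Y+\varepsilon^{-1}\|J\|_{L^2}+\varepsilon^{1/2}\|G\|_W\lesssim\delta_\varepsilon.\tag{7.3}$$
By (2.11), $K^\varepsilon-K_\varepsilon=\mathcal O(\varepsilon\omega)$. The $L^2$ statements in (b) and (c) now follow from (3.1), (3.3) and (7.3).

For $F'$ as in (d), the difference $G'=F'-F^\varepsilon$ satisfies $G'=2\mathcal B(G,G')+\mathcal B(G',G')$. By (7.1) and (7.2),
$$\|G'\|_\sharp\le C\big(\delta_\varepsilon/\varepsilon+\mathsf s(G')\big)\|G'\|_\sharp.$$
Thus $G'=0$ when $c$ and $\varepsilon$ are small. This proves (d).

### 7.2. A gain in the local averages

Fix $x_0\in\bar\Omega$ and $0<\alpha\le\frac14$, and put $\varrho=(|x-x_0|^2+\varepsilon^2)^{-\alpha}$. This weight is bounded in $L^3(\Omega)$, and in $L^2$ of the surfaces $\{d=t\}$ near the boundary, uniformly in all parameters.

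The function $\varrho G$ satisfies the equation of Proposition 6, with boundary datum $\varrho r_a$ and source
$$\varrho S_a+Q\big(2(F_a-M)+G,\ \varrho G\big)+\varepsilon(v\cdot\nabla\log\varrho)\,\varrho G.$$

Consider the last term. Its $Y^*$ norm is the supremum, over $\|\phi\|_Y\le1$, of
$$\varepsilon^{-1}\iint m\,(v\cdot\nabla\log\varrho)(\varrho h)\phi.$$
Decompose both $\varrho h$ and $\phi$ as in the definition of $Y$. By parity and (2.1),
$$\int Mv\,(\theta_0\chi+b_0\cdot v)(\theta_0'\chi+b_0'\cdot v)\,dv=0.$$
So the product of the two $H_0^1$ parts contributes only through $\varepsilon^4\mu_*$. For the other products, use $|\nabla\log\varrho|\lesssim\alpha/(|x-x_0|+\varepsilon)$ and Hardy's inequality $\|f/|x-x_0|\|_{L^2}\lesssim\|\nabla f\|_{L^2}$. The norm is therefore at most $C\alpha\|\varrho h\|_Y$, with $C$ independent of $\alpha$.

The remaining terms in Proposition 6 are bounded as follows:
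$$\begin{aligned}\|\varrho S_a\|_{Y^*}+\varepsilon^{-1/2}|\varrho r_a|_\gamma&\lesssim\delta_\varepsilon&&\text{by Lemma 4, (3.1), (4.4)},\\ \|\varrho h\|+\varepsilon^{-1}\|\varrho J\|_{L^{6/5}}&\lesssim\delta_\varepsilon&&\text{by Hölder, (7.1), (7.3)},\\ \varepsilon^{-1}|\Lambda(\varrho G)|\lesssim\varepsilon^{-1}\|p\|_{L^2}+\|h\|&\lesssim\delta_\varepsilon&&\text{by (4.1), (4.4)},\\ \|Q(2(F_a-M)+G,\varrho G)\|_{Y^*}&\lesssim|\log\varepsilon|^{1/2}\delta_\varepsilon&&\text{by (4.3), (7.3)}.\end{aligned}$$
Recall that $L^{6/5}\subset H^{-1}$. Fix $\alpha$ small enough to absorb $C\alpha\|\varrho h\|_Y$. Then $\|\varrho h\|_Y\lesssim\varepsilon^{3/2}|\log\varepsilon|$, uniformly in $x_0$.

Since $\varrho\gtrsim\varepsilon^{-2\alpha}$ for $|x-x_0|<\varepsilon$, (6.1) gives
$$[h]\lesssim\varepsilon^{1+2\alpha}|\log\varepsilon|\lesssim\varepsilon^{1+\alpha}.\tag{7.4}$$

### 7.3. The pointwise estimates

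Put $\omega_0=(\varepsilon+d+|v\cdot n|)^{-1}$. By Lemma 4, both $|S_a|$ and $|r_a|$ are at most $C\varepsilon^2\omega_0\langle v\rangle^{-2}W$. Along characteristics,
$$\omega_0(x-\varepsilon sv,v)\le(1+Cs\langle v\rangle^2)\,\omega_0(x,v).$$
By (6.3), the function $G_s=\mathcal DS_a+\mathcal Er_a$ satisfies $|G_s|\lesssim\varepsilon^2\omega_0W$. Integrating in velocity, with the help of (2.4) and (2.5), we get
$$\|\mathcal KG_s\|_W+\|\mathcal JG_s\|_{L^\infty}\lesssim\varepsilon^2|\log\varepsilon|,\qquad[G_s/m]\lesssim\varepsilon^{3/2}.$$

The difference $G-G_s$ solves (5.1) with
$$S=Q(G,G)+\mathcal KG_s+2Q(F_a-M,G_s),\qquad r=M_w\mathcal JG_s.$$
The norms of these data in (6.2) are $O(\varepsilon^2|\log\varepsilon|)$. By (6.2) and (7.4),
$$|G|\lesssim(\varepsilon^{1+\alpha}+\varepsilon^2\omega_0)W.$$
With (3.3) and $K^\varepsilon-K_\varepsilon=\mathcal O(\varepsilon\omega)$, this proves the pointwise bound in (b). That bound implies (a). Integrating it against $v$ gives the first bound in (c).

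### 7.4. Positivity

Write $F^\varepsilon=F_+-F_-$, and put $g=\mu_*^{3/4}$ and $A=\|F_-/g\|_{L^\infty}$. By (a), the collision frequency satisfies $\nu[F^\varepsilon]\ge c\langle v\rangle$, the incoming data $M_w\mathcal JF^\varepsilon$ are positive, and $F_+\le M+C\varepsilon g$. By (2.4) and the gain estimate in Lemma 5,
$$\varepsilon v\cdot\nabla F^\varepsilon+\nu[F^\varepsilon]F^\varepsilon=Q^+(F^\varepsilon,F^\varepsilon)\ge-2Q^+(F_+,F_-)\ge-C(1+\varepsilon\langle v\rangle)Ag.$$
Integrating along characteristics gives $F_-/g\le C(\langle v\rangle^{-1}+\varepsilon)A$.

Choose $R$, independent of $\varepsilon$, so that the right side is at most $A/2$ for $|v|\ge R$ and small $\varepsilon$. By (a), $F_-=0$ for $|v|\le R$ and small $\varepsilon$. Hence $A\le A/2$, and $F^\varepsilon\ge0$. This completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

Put $\Theta=T^{3/2}$ and $U=(j,\nabla\Theta)$. By §2.1, the ghost system is $\operatorname{div}j=0$ together with
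$$-\Delta\Theta=N_1(\Theta;U),\qquad\int\big(2\lambda_0\Theta\,Dj-N_2(\Theta;U)\big):\nabla\psi=0\quad(\psi\in V).\tag{8.1}$$
The $N_i$ are quadratic in $U$, with coefficients analytic in $\Theta>0$, and $N_1$ is a multiple of $\Theta^{-1/3}j\cdot\nabla\Theta$. Since $H^2\subset L^\infty$ and $H^1\subset L^6$, (8.1) defines a smooth map from $\{\Theta\in H^2:\min\Theta>0\}\times H^1$ to $L^2\times V'$.

A solution in this class with smooth data is smooth. Indeed, elliptic regularity gives successively $\Theta\in W^{2,3}$, $\Theta\in W^{2,5}\subset C^1$, $j\in W^{1,3}$, and $j\in W^{1,p}$ for all finite $p$. Schauder estimates then apply.

**Part 1.** At a constant temperature with $j=0$, the first equation of (2.2) is $\Delta\theta=0$, so $\theta=0$. The second is then the homogeneous Stokes system. Thus constants are admissible.

The boundary value $j=2\beta_0\nabla_{\partial\Omega}\sqrt{T_w}$ is tangential and depends smoothly on $T_w\in H^{3/2}$, with values in $H^{1/2}$. Such fields have a bounded linear divergence-free extension to $H^1$. Openness now follows from the implicit function theorem and the openness of invertibility.

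**Part 2.** Take $j=0$ and $\Theta=A_\vartheta+B_\vartheta/|x|$ with the prescribed boundary values. The field $\operatorname{div}N_2$ is radial, hence a gradient, so (8.1) holds for every $\vartheta>0$.

The linearized operators form a real-analytic family of Fredholm operators of index zero, invertible at $\vartheta=1$. By the analytic Fredholm theorem, they are invertible outside a discrete set.

**Part 3.** Write $r=|x|$, $e=x/r$ and $t=(r-1)/\delta$. Put
$$X=\beta_0T_0^{-1/2}\nabla_{\mathbb S^2}T_0,\qquad g(t)=t(1-t)(1-2t),$$
$$\Theta_0=T_0(e)^{3/2},\qquad j_0=\frac{g'(t)}rX(e)-\frac{\delta g(t)}{r^2}(\operatorname{div}_{\mathbb S^2}X)\,e.$$
Then $\operatorname{div}j_0=0$. The conditions (1.4) hold on both spheres, because $g=0$ and $g'=1$ at $t=0,1$. Also $j_0=O(1)$ and $\nabla j_0=O(\delta^{-1})$. Since $g'''=12$,
$$\operatorname{div}(2\Theta_0Dj_0)=12\delta^{-2}\Theta_0X/r+O(\delta^{-1})=\nabla(6\beta_0\delta^{-2}T_0^2)+O(\delta^{-1}).\tag{8.2}$$

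Seek $(\Theta,j)=(\Theta_0+\theta,\ j_0+w)$ with $(\theta,w)\in(H^2\cap H_0^1)\times V$. Use the norm $\mathsf n=\|\Delta\theta\|_{L^2}+\|\nabla w\|_{L^2}$, and the corresponding dual norm on $V'$.

After dilation by $1/\delta$, the shell has unit thickness and a uniformly smooth boundary. The Poincaré, local elliptic and Sobolev inequalities therefore give, uniformly in $\delta$,
$$\|\theta\|_{L^2}\lesssim\delta^2\mathsf n,\qquad\|w\|_{L^2}\lesssim\delta\,\mathsf n,\qquad\|\theta\|_{L^\infty}\lesssim\delta^{1/2}\mathsf n,\qquad\|(w,\nabla\theta)\|_{L^4}\lesssim\delta^{1/4}\mathsf n.$$
Since $|\Omega|\simeq\delta$, (8.2) shows that $(\Theta_0,j_0)$ solves (8.1) up to $O(\delta^{1/2})$ in $L^2\times V'$.

The principal part $(\theta,w)\mapsto(-\Delta\theta,\ -\operatorname{div}(2\lambda_0\Theta_0Dw))$ has a uniformly bounded inverse, by Korn's inequality in $H_0^1$. The remaining terms are $\theta Dj_0$, $\theta Dw$, $N_1$ and $N_2$. On the ball $\mathsf n\le1$ we have $\|U\|_{L^4}\lesssim\delta^{1/4}$. The inequalities above then show that the derivatives of these terms, as maps into $L^2$, have norm $O(\delta^{1/2})$.

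For small $\delta$, the contraction principle gives a solution with $\Theta>0$. The derivative at this solution is a small perturbation of the principal part, hence invertible. The solution is therefore smooth and nondegenerate. ∎
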